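\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{othertheorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{question}[prop]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LE}{\mathit{LE}}
\newcommand{\w}[1]{\mathsf{#1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trace}{tr}

\begin{document}

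\title{Uniform hyperbolicity versus small Lyapunov exponents\\
for H\"older $\mathit{SL}(2,\mathbb{R})$ cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of Ma\~n\'e and Bochi, a generic continuous $\mathit{SL}(2,\R)$ cocycle is uniformly hyperbolic or has zero Lyapunov exponents. We determine what becomes of this dichotomy in the H\"older topologies $C^r$, $0<r<1$.

Over a mixing subshift of finite type or a transitive Anosov diffeomorphism, with a Gibbs measure, we prove that every cocycle of little H\"older class that is not uniformly hyperbolic is a $C^r$ limit of cocycles with exponent at most $r\chi/2$. Here $\chi$ is the expansion rate of the base. In particular, the generic cocycle is uniformly hyperbolic or has exponent at most $r\chi/2$. The constant is that of the fiber bunching condition, and for subshifts it is optimal. There is a version for Schr\"odinger cocycles.

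Over any irrational rotation of the circle, we obtain that the generic little H\"older cocycle is uniformly hyperbolic or has zero exponents.
\end{abstract}

\section{Introduction and statement of the results}

\emph{In what follows $\G$ stands for $\mathit{SL}(2,\R)$, and $r\in(0,1)$ is fixed.}

Let $T$ be a bi-Lipschitz homeomorphism of a compact metric space $(X,d)$, with an ergodic invariant probability $\mu$. A continuous map $A\colon X\to\G$ is called a \emph{cocycle}. For $n\ge 0$ put
$$
A^n(x)=A(T^{n-1}x)\cdots A(x), \qquad A^{-n}(x)=A^n(T^{-n}x)^{-1}.
$$
The upper Lyapunov exponent
$$
\LE(A)=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\mu=\inf_{n\ge1}\frac1n\int\log\|A^n\|\,d\mu
$$
is an upper semicontinuous function of $A$.

The cocycle is \emph{uniformly hyperbolic} if there are $c>0$ and $\tau>1$ such that $\|A^n(x)\|\ge c\tau^n$ for all $x$ and all $n\ge0$. Such cocycles form an open set, on which $\LE$ is continuous. Uniform hyperbolicity fails exactly when there are a point $x$ and a unit vector $v$ with
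\begin{equation}\label{e.bounded}
\|A^n(x)v\|\le 1\quad\text{for all } n\in\Z .
\end{equation}
See \cite{Yo,DFLY} for these facts.

Perturbations will be measured in the $C^r$ norm
$$
\|F\|_r=\sup_x\|F(x)\|+\sup_{x\ne y}\frac{\|F(x)-F(y)\|}{d(x,y)^r}.
$$
Let $\cH^r$ be the \emph{little H\"older space}, formed by the cocycles such that $\|A(x)-A(y)\|=o(d(x,y)^r)$ uniformly as $d(x,y)\to0$. It is complete, Lipschitz cocycles are dense in it, and it contains every cocycle that is H\"older with some exponent larger than $r$. The \emph{expansion rate} of the base is
$$
\chi=\lim_{n\to\infty}\frac1n\log\max\big(\Lip T^n,\ \Lip T^{-n}\big).
$$

We study two kinds of base dynamics:
\begin{description}
\item[{\it Hyperbolic situation:}]
$T$ is either a nontrivial mixing two-sided subshift of finite type, or a transitive Anosov diffeomorphism of a closed connected manifold. The measure $\mu$ is the equilibrium state of a H\"older potential. Subshifts carry the metric $d(x,y)=\vartheta^{\min\{|n|;\;x_n\ne y_n\}}$, with $0<\vartheta<1$, so that $\chi=\log(1/\vartheta)$. (For subshifts only $\vartheta^r$ matters, and the assumption $r<1$ is no restriction.)
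\item[{\it Quasiperiodic situation:}]
$T$ is an irrational rotation of $\T=\R/\Z$ and $\mu$ is Lebesgue measure. Here $\chi=0$.
\end{description}

In the $C^0$ topology, the Ma\~n\'e--Bochi theorem \cite{B} says that the continuity points of $\LE$ are the uniformly hyperbolic cocycles and those with $\LE=0$. The problem addressed here is \emph{what remains of that theorem in a H\"older topology.}

In the hyperbolic situation the exponent cannot be expected to vanish, since it is positive on an open and dense set of H\"older cocycles \cite{BGV,V}. More is known for cocycles over subshifts that are \emph{fiber bunched}, meaning that $\sup\|A^n\|^2<e^{nr\chi}$ for some $n$. On those, $\LE$ is continuous, by a theorem of Backes, Brown and Butler \cite{BBB}.

Without bunching, Bocker and Viana \cite{BoV} found diagonal, locally constant cocycles at which $\LE$ is discontinuous in the H\"older topology. Butler \cite{Bu} obtained such examples arbitrarily close to the bunching inequality, and other explicit families appear in \cite{MS,Sa}. These works leave open whether discontinuity is a peculiarity of those families or the general behavior of unbunched cocycles. We show that it is the general behavior.

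\begin{defn}
A cocycle $A\in\cH^r$ \emph{satisfies the H\"older dichotomy} if:
\begin{itemize}
\item either $A$ is uniformly hyperbolic;
\item or $2\LE(A)\le r\chi$.
\end{itemize}
\end{defn}

The second alternative is an averaged, non-strict form of fiber bunching. If one sets $r=0$ or $\chi=0$, it becomes $\LE(A)=0$.

\subsection{The hyperbolic case}

The main result is:

\begin{theorem}\label{t.main}
In the hyperbolic situation, let $A\in\cH^r$ be a cocycle that is not uniformly hyperbolic. Then $A$ is a $C^r$ limit of cocycles $\tilde A\in\cH^r$ that are not uniformly hyperbolic and satisfy $2\LE(\tilde A)\le r\chi$.
\end{theorem}

The continuity points of a semicontinuous function on a complete metric space form a residual set. Hence:

\begin{corol}\label{c.dich}
In the hyperbolic situation, every continuity point of $\LE\colon\cH^r\to\R$ satisfies the H\"older dichotomy. In particular the generic $A\in\cH^r$ does.
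\end{corol}

For instance, take any i.i.d.\ product of finitely many matrices of $\G$ that has positive exponent and is not uniformly hyperbolic. It is a discontinuity point in the $C^r$ topology for every $r<2\LE/\chi$. No invariant direction or other algebraic structure is needed.

The constant cannot be lowered:

\begin{prop}\label{p.sharp}
In the hyperbolic situation, assume that $T$ is a subshift or a linear automorphism of $\T^2$. For every $\lambda<r\chi/2$ there is a nonempty open subset of $\cH^r$ whose elements are not uniformly hyperbolic and have $\LE>\lambda$.
\end{prop}

Let us describe the proof of theorem~\ref{t.main}. It is built on an idea of Bochi and Fayad \cite{BF}, who keep $A$ fixed and perturb $T$. They observe that an elliptic product whose trace can be varied makes the cocycle \emph{rich}: there are products that send any direction to any other. Then they rearrange the dynamics into towers, in which a long hyperbolic stretch is followed by a short passage through the rich region. That passage sends the expanding direction to the contracting one, and the exponent falls.

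We are not allowed to change $T$. But a hyperbolic base already contains every concatenation of orbit segments. So richness gives one homoclinic orbit on which the expanding direction is sent exactly to the contracting one. The task is then to extend this coincidence to a set of positive measure. When $2\LE>r\chi$, the Oseledets directions are H\"older with an exponent \emph{larger} than $r$ on most of a suitable cylinder near that orbit. The angle between them can therefore be removed by a $C^r$-small perturbation. The tower over this cylinder fills a definite part of the space, and the exponent falls by a definite amount.

Perturbations supported on long cylinders were used in \cite{BoV,Bu}. Making the two directions agree on a whole neighborhood of a tangency is also the mechanism of the quasiperiodic examples of Wang and You \cite{WY}.

\begin{rem}
Theorem~\ref{t.main} makes no claim about continuity at cocycles with $2\LE\le r\chi$. Nor does it bring the exponent down to zero, as can be done for the diagonal examples of \cite{BoV}.
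\end{rem}

\subsection{The Schr\"odinger case}

For a real function $W$ on $X$, let
$$
S_W=\begin{pmatrix} W&-1\\ 1&0\end{pmatrix}.
$$
Given a continuous potential $V\colon X\to\R$, let $\Spec(V)$ be the compact set of energies $E\in\R$ such that $S_{E-V}$ is not uniformly hyperbolic. By Johnson's theorem \cite{J}, it is the almost sure spectrum of the operators $(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+V(T^nx)\psi_n$.

\begin{theorem}\label{t.schr}
In the hyperbolic situation, for the generic little $r$-H\"older potential $V$, the inequality $2\LE(S_{E-V})\le r\chi$ holds on a residual subset of $\Spec(V)$.
\end{theorem}

The bound does not depend on the size of $V$. It complements the positivity results of Avila, Damanik and Zhang \cite{ADZ} for H\"older potentials over the same bases.

\subsection{The quasiperiodic case}

Over rotations, examples of discontinuity are known in the smooth and Gevrey classes \cite{WY,XZ}. On the other hand, $\LE$ is continuous on smooth monotonic cocycles \cite{AK}, so the Ma\~n\'e--Bochi dichotomy is false in class $C^\infty$. It does hold below Lipschitz regularity, with no arithmetic condition:

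\begin{theorem}\label{t.qp}
In the quasiperiodic situation, $A$ is a continuity point of $\LE\colon\cH^r\to\R$ if and only if $A$ is uniformly hyperbolic or $\LE(A)=0$. In particular one of these alternatives holds for the generic $A\in\cH^r$.
\end{theorem}

\subsection{Structure of the paper}

Section~\ref{s.main} contains the proof of theorem~\ref{t.main}. Proposition~\ref{p.sharp} and theorem~\ref{t.schr} are proved in section~\ref{s.conseq}. Section~\ref{s.qp} contains the proof of theorem~\ref{t.qp}, which is independent of the previous ones, and some questions. Three auxiliary facts about products of matrices are collected in the appendix.

\section{Proof of theorem~\ref{t.main}}\label{s.main}

In this section we are in the hyperbolic situation. After recalling the symbolic coding, we proceed as follows:
\begin{itemize}
\item In \S~\ref{ss.tangency} we create an elliptic periodic orbit. We use it to produce a homoclinic orbit on which the expanding and contracting directions coincide.
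\item In \S~\ref{ss.tails} we show that typical pasts and futures can be attached to a long piece of that orbit.
\item In \S~\ref{ss.spread} we construct the perturbation and estimate the return times to its support.
\item In \S~\ref{ss.end} we show that the exponent falls by a definite amount, and conclude.
\end{itemize}

\subsection{Notations and tools}\label{ss.coding}

Finite words are written $\w u,\w v,\dots$. The length of $\w u$ is $|\w u|$, and $[\w u]$ is the cylinder that shows $\w u$ from coordinate $0$ on. The \emph{past} and the \emph{future} of a sequence $\omega$ are $(\omega_j)_{j<0}$ and $(\omega_j)_{j\ge0}$; a dot separates them. Sets of pasts or of futures are regarded as sets of two-sided sequences.

There exist a mixing subshift of finite type $(\Omega,\sigma)$, a continuous surjection $\pi\colon\Omega\to X$ with $\pi\sigma=T\pi$, and a fully supported ergodic measure $\nu$ with $\pi_*\nu=\mu$, such that the following holds for some $C_0>1$, $\kappa\in(0,1)$ and $\eps_0>0$.
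\begin{itemize}
\item[(H1)] If $\omega$ and $\omega'$ agree on $[-n,n]$, then $d(\pi\omega,\pi\omega')\le C_0\kappa^n$.
\item[(H2)] We have $\nu[\w u]\le C_0\kappa^{|\w u|}$. If $\w{uv}$ is admissible, then
$$C_0^{-1}\nu[\w u]\,\nu[\w v]\le\nu[\w{uv}]\le C_0\,\nu[\w u]\,\nu[\w v].$$
\item[(H3)] Call two words of length $n$ \emph{neighbors} if their cylinders contain points $\omega,\omega'$ with $d(T^j\pi\omega,T^j\pi\omega')\le\eps_0$ for $0\le j<n$. Then the cylinders of the neighbors of $\w u$ have total measure at most $C_0\,\nu[\w u]$.
\end{itemize}
For a subshift, take $\pi$ to be the identity and $\eps_0<1$. Then (H2) follows from the Gibbs property, and each word is its own only neighbor.

For an Anosov diffeomorphism, take a Markov partition of diameter less than a small $\eps_0$; see \cite{Bow}. The cylinders of the neighbors of $\w u$ project into the Bowen ball of length $|\w u|$ and radius $3\eps_0$ about any point of $\pi[\w u]$. So (H3) follows from the Gibbs property of $\mu$ for Bowen balls \cite[\S~20.3]{KH}.

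By (H2), two measurable sets $F,F'$ that depend on disjoint intervals of coordinates satisfy
\begin{equation}\label{e.indep}
\nu(F\cap F')\le C_0\,\nu(F)\,\nu(F').
\end{equation}

We write $A(\omega)$ for $A(\pi\omega)$. This lifting affects neither the exponent nor uniform hyperbolicity. If $\w{uu}$ is admissible, let $\w u^\infty=\cdots\w{uu}.\w{uu}\cdots$, and call $A^{|\w u|}(\w u^\infty)$ the \emph{monodromy} of $\w u$.

Let $\cE\subset\cH^r$ be the set of cocycles for which some monodromy is elliptic, that is, has trace in $(-2,2)$. This set is open and contains no uniformly hyperbolic cocycle.

Let $R_\theta$ be the rotation of angle $\theta$. We will use the following two results.

\begin{lemma}[Avila; lemma 2 in \cite{Yo}]\label{l.avila}
There is $C>0$ such that for any $A_0,\dots,A_{n-1}\in\G$ one can find $\theta$ with
$$
|\theta|\le\frac Cn\log\|A_{n-1}\cdots A_0\|
\quad\text{and}\quad
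|\trace(R_\theta A_{n-1}\cdots R_\theta A_0)|\le2 .
$$
\end{lemma}

\begin{othertheorem}[Kalinin; theorem 1.4 in \cite{K}]\label{t.kalinin}
For a H\"older cocycle over $(\Omega,\sigma)$, the Lyapunov exponents of an ergodic measure are limits of Lyapunov exponents of periodic orbits.
\end{othertheorem}

\subsection{From an elliptic orbit to a tangency}\label{ss.tangency}

Parametrize lines in $\R^2$ by their angle, modulo a half turn. Given $A_0,\dots,A_{n-1}\in\G$, choose lifts to $\R$ of their actions on lines. Let $F_\theta$ be the resulting lift of $R_\theta A_{n-1}\cdots R_\theta A_0$, and let $\rho(\theta)$ be its translation number.

The function $\rho$ is continuous and nondecreasing. The product is elliptic exactly when $\rho(\theta)$ is not a multiple of a half turn. Since $F_{\theta+\delta}\ge F_\theta+\delta$ for $\delta>0$, the function $\rho$ is not constant in any neighborhood of a parameter where the trace lies in $[-2,2]$.

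The next lemma adapts the way lemma~\ref{l.avila} is used in \cite{BF}.

\begin{lemma}\label{l.elliptic}
Every $A\in\cH^r$ that is not uniformly hyperbolic lies in the closure of $\cE$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. By mixing and uniform continuity, there is $n_0$ with the following property. For all $\omega$ and $n$ there is $\omega'$ of period $n+n_0$ such that, for $0\le j<n$, the actions of $A(\sigma^j\omega)$ and $A(\sigma^j\omega')$ on lines have $\delta$-close lifts.

Put $A_j=A(\sigma^j\omega)$ for $0\le j<n$, and $A_j=A(\sigma^j\omega')$ for $n\le j<n+n_0$. As $A$ is not uniformly hyperbolic, we can choose $n$ and $\omega$ so that $n$ is large and $\frac1n\log\|A^n(\omega)\|$ is small. Then lemma~\ref{l.avila}, applied to the matrices $A_j$, gives a parameter $\theta_1$ with $|\theta_1|\le\delta$.

Let $\rho$ and $\rho'$ be the translation numbers attached to $(A_j)$ and to $(A(\sigma^j\omega'))$. Comparing the lifts factor by factor, we get
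$$
\rho'(\theta_1+2\delta)\ge\rho(\theta_1+\delta)>\rho(\theta_1-\delta)\ge\rho'(\theta_1-2\delta).
$$
So $\rho'$ is not constant on $[-3\delta,3\delta]$, and $R_\theta A\in\cE$ for some $\theta$ in that interval.
\end{proof}

\begin{defn}\label{d.prepared}
A Lipschitz cocycle $B$ is \emph{prepared} if there are words $\w p$, $\w e$, $\w c$ such that:
\begin{itemize}
\item[(P1)] The monodromy $P$ of $\w p$ has spectral radius $e^{\lambda|\w p|}$ with $2\lambda>r\chi$. The monodromy $E$ of $\w e$ is elliptic.
\item[(P2)] The sequence $\omega^*=\cdots\w{ppcpp}\cdots$, with the origin somewhere in $\w c$, is admissible. There is a unit vector $v$ such that $B^n(\omega^*)v\to0$ both as $n\to+\infty$ and as $n\to-\infty$.
\item[(P3)] $B$ is constant near each point of the compact set $\Lambda\subset X$ formed by the orbits of $\pi\w p^\infty$, $\pi\w e^\infty$ and $x^*=\pi\omega^*$.
\end{itemize}
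\end{defn}

A periodic sequence of matrices has no nonzero solution that decays in both directions. So (P2) implies that $x^*$ is not periodic.

The following is the richness argument.

\begin{lemma}\label{l.prepared}
If $A\in\cE$ and $2\LE(A)>r\chi$, then $A$ is a $C^r$ limit of prepared cocycles.
\end{lemma}

\begin{proof}
By theorem~\ref{t.kalinin}, there are words $\w p$ and $\w e$ satisfying (P1). That condition is open, so we may assume that $A$ is Lipschitz.

A Lipschitz cocycle can be made constant near a given point $x$ without changing its value at $x$. To do so, replace $A(y)$ on the ball of radius $2\delta$ about $x$ by
\begin{equation}\label{e.flatten}
A(x)\exp\big(\beta(y)\log(A(x)^{-1}A(y))\big),
\qquad \beta(y)=\max\big(0,\ d(x,y)/\delta-1\big).
\end{equation}
The change has size $O(\delta)$ and Lipschitz constant $O(1)$, so its $C^r$ norm is $O(\delta^{1-r})$. We may thus assume that $A$ is constant near each point of the two periodic orbits. By (H1), there is $j_0$ such that $A(\omega')=A(\omega)$ whenever $\omega$ is a shift of $\w p^\infty$ or $\w e^\infty$ and $\omega'$ agrees with it on $[-j_0,j_0]$.

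Consider the cocycles $R_\theta A$ for $\theta$ in a small interval $[\theta_-,\theta_+]$ around $0$, on which (P1) persists. Let $P_\theta$ and $E_\theta$ be the two monodromies. Let $u_\theta$ and $s_\theta$ be the expanding and contracting eigenlines of $P_\theta$. The translation number $\rho$ of $E_\theta$ satisfies $\rho(\theta_-)\ne\rho(\theta_+)$.

Choose words $\w a,\w b$ such that $\w{pae}$ and $\w{ebp}$ are admissible, and consider the sequence $\cdots\w{ppa}\w e^k\w{bpp}\cdots$. Along its central block $\w p^{j_0}\w a\w e^k\w b\w p^{j_0}$, the product of the matrices has the form
$$
M_{k,\theta}=Q'_{k,\theta}\,E_\theta^{\,k-2j_0}\,Q_{k,\theta},
$$
where the number of factors in $Q_{k,\theta}$ and $Q'_{k,\theta}$ does not depend on $k$. Outside that block, the matrices are those of the periodic orbit $\w p^\infty$.

As $\theta$ runs from $\theta_-$ to $\theta_+$, the lifted angle of $M_{k,\theta}u_\theta$ changes by
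$$
k\big(\rho(\theta_+)-\rho(\theta_-)\big)+O(1).
$$
The change in the angle of $s_\theta$ does not depend on $k$. So for large $k$ there is $\theta$ with $M_{k,\theta}u_\theta=s_\theta$. This gives (P2) for $R_\theta A$, with $\w c=\w a\w e^k\w b$.

Only finitely many points of $\Lambda$ can fail (P3), and they are isolated in $\Lambda$. Apply \eqref{e.flatten} at each of them, with a small $\delta$. The values on $\Lambda$ do not change, and the resulting cocycle is prepared.
\end{proof}

\subsection{Typical pasts and futures}\label{ss.tails}

From here through proposition~\ref{p.drop}, we fix a prepared cocycle $B$ with $2\LE(B)>r\chi$. We also fix $\gamma$ with
$$
r\chi/2<\gamma<\min\big(\lambda,\LE(B)\big).
$$
Let $u_P$ and $s_P$ be the expanding and contracting eigenlines of $P$. By (P3) and (H1), we can choose $j_0$ so that $B(\omega')=B(\omega)$ whenever $\pi\omega\in\Lambda$ and $\omega'$ agrees with $\omega$ on $[-j_0,j_0]$.

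Call $\omega$ \emph{$C$-stable} if there is a unit vector $s(\omega)$ with
$$
\|B^n(\omega)s(\omega)\|\le Ce^{-\gamma n}\quad\text{for all }n\ge0 .
$$
Since $\det B=1$, the line spanned by $s(\omega)$ is unique, and we give it the same name. It depends only on $\pi\omega$. The set of $C$-stable sequences is closed, and by uniqueness the line $s(\omega)$ is continuous on it. Define \emph{$C$-unstable} sequences and $u(\omega)$ in the same way, with $B^{-n}$ in place of $B^n$.

\begin{lemma}\label{l.tails}
Given $\eta>0$, there exist constants $C,a,N_0>0$, a word $\w w^+$ beginning with $\w p^{j_0}$, and a closed set of futures $G^+\subset[\w w^+]$ such that:
\begin{itemize}
\item $\nu(G^+)\ge(1-\eta)\,\nu[\w w^+]$;
\item if the future of $\omega$ is in $G^+$ and its past ends with $\w p^{N_0}$, then $\omega$ is $C$-stable and $\angle(s(\omega),u_P)\ge a$.
\end{itemize}
\end{lemma}

\begin{proof}
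Call a future $\xi$ \emph{regular} if there is $C$ such that all sequences with future $\xi$ are $C$-stable. In that case $s$ is a continuous function of the past. Prefixing an admissible word to a regular future gives a regular future.

If $\omega$ and $\omega'$ have the same future, then $\|B(\sigma^n\omega)-B(\sigma^n\omega')\|=O(\kappa^n)$ uniformly, by (H1). Also $\frac1n\log\|B^n(\omega)\|\to\LE(B)>\gamma$ for almost every $\omega$. So, by proposition~\ref{p.ruelle}, almost every future is regular.

Let $\xi$ be a regular future such that $\w e\xi$ is admissible. Choose $\w a$ with $\w{pae}$ admissible, and put
$$
\omega_k=\cdots\w{pp}\,.\,\w p^{j_0}\w a\w e^k\xi .
$$
We claim that $s(\omega_k)\ne u_P$ for some $k$.

The product along the block $\w p^{j_0}\w a\w e^k$ is $Q_k'E^{k-2j_0}Q_k$, where $Q_k$ and $Q_k'$ converge as $k\to\infty$. It sends $s(\omega_k)$ to the line $s(\cdots\w{pa}\w e^k.\xi)$, which converges too. Suppose that $s(\omega_k)=u_P$ for all $k$, and let $Q=\lim Q_k$. The powers of $E$ are bounded, so the lines $E^kQu_P$ converge. Their limit is fixed by the elliptic matrix $E$, which is impossible. This proves the claim.

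By the claim and (H2), a set of positive measure of regular futures $\xi'$ begin with $\w p^{j_0}$ and satisfy $s(\cdots\w{pp}.\xi')\ne u_P$. By continuity in the past, each of them has the second property of the lemma for some $C$, $a$, $N_0$. So we can fix these constants in such a way that the closed set $G$ of futures that begin with $\w p^{j_0}$ and have that property has positive measure.

By martingale convergence, $G$ has relative measure at least $1-\eta$ in some long cylinder $[\w w^+]$. Take $G^+=G\cap[\w w^+]$.
\end{proof}

Reversing time, we get a word $\w w^-$ ending with $\w p^{j_0}$, and a closed set $G^-$ of pasts that end with $\w w^-$, of relative measure at least $1-\eta$. If the past of $\omega$ is in $G^-$ and its future begins with $\w p^{N_0}$, then $\omega$ is $C$-unstable and $\angle(u(\omega),s_P)\ge a$.

We fix all these objects for $\eta=1/(16C_0^2)$.

\subsection{Spreading the tangency}\label{ss.spread}

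Let $N$ be large, and put $t=N|\w p|$. From now on, $C$ denotes constants that do not depend on $N$. Consider the word
$$
\w z_N=\w w^-\,\w p^N\,\w c\,\w p^N\,\w w^+ .
$$
Let $Z_N$ be the cylinder that shows $\w z_N$, with $\w c$ placed as in $\omega^*$. Let $K_N$ be the set of $\omega\in Z_N$ such that the part of $\omega$ starting at $\w w^+$ lies in $G^+$, and the part ending with $\w w^-$ lies in $G^-$. By (H2),
\begin{equation}\label{e.K}
\nu(Z_N\smallsetminus K_N)\le2C_0^2\eta\,\nu(Z_N)=\tfrac18\,\nu(Z_N).
\end{equation}

Choose $r'\in(r,1)$ and $\chi''>\chi'>\chi$ such that
\begin{equation}\label{e.exponents}
r'\chi''<2\gamma .
\end{equation}
Then $\Lip T^n\le Ce^{\chi'|n|}$ for all $n\in\Z$.

\begin{lemma}\label{l.directions}
Every $\omega\in K_N$ is $C$-stable and $C$-unstable. Moreover, for all $y,y'\in\pi K_N$,
$$
\angle(s(y),v)\le Ce^{-2\gamma t}
\quad\text{and}\quad
\angle(s(y),s(y'))\le C\,d(y,y')^{r'} .
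$$
The same estimates hold for $u$.
\end{lemma}

The second estimate is a two-dimensional form of the H\"older continuity of Oseledets directions on Pesin sets; compare \cite{Br}.

\begin{proof}
Let $\omega\in K_N$. From the origin to the beginning of $\w w^+$, the matrices along $\omega$ are those along $\omega^*$. Their product is $P^{N-j_0}Q$, where $Q$ is a fixed matrix. By (P2), $Qv\in s_P$.

At the beginning of $\w w^+$, lemma~\ref{l.tails} provides a stable unit vector $s'$ with $\angle(s',u_P)\ge a$. Hence, for all $i\ge0$,
$$
C^{-1}e^{\lambda i|\w p|}\le\|P^{-i}s'\|\le Ce^{\lambda i|\w p|}
\quad\text{and}\quad
\angle(P^{-i}s',s_P)\le Ce^{-2\lambda i|\w p|}.
$$
Let $s(\omega)$ be the normalization of $Q^{-1}P^{-(N-j_0)}s'$. Its iterates decay at rate $\lambda$ until the beginning of $\w w^+$, and at rate $\gamma$ afterwards. So $\omega$ is $C$-stable, and $\angle(s(\omega),v)\le Ce^{-2\lambda t}$.

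Now take $y,y'\in\pi K_N$, and put $v_n=B^n(y)s(y)$ and $v'_n=B^n(y')s(y')$. We have
$$
\det(v_{n+1},v'_{n+1})-\det(v_n,v'_n)=\det\big(v_{n+1},\,[B(T^ny')-B(T^ny)]\,v'_n\big).
$$
Since $\det(v_n,v_n')\to0$, summing over $n\ge0$ gives
$$
|\det(s(y),s(y'))|
\le C\sum_{n\ge0}e^{-2\gamma n}\,d(T^ny,T^ny')^{r'}
\le C\,d(y,y')^{r'}\sum_{n\ge0}e^{(r'\chi'-2\gamma)n}.
$$
The last series converges by \eqref{e.exponents}. The proof for $u$ is symmetric.
\end{proof}

Let $U_N\subset X$ be the open neighborhood of $\pi K_N$ of radius $\delta_N=e^{-\chi''t}$.

\begin{lemma}\label{l.perturb}
There are cocycles $B_N\in\cH^r$, converging to $B$ in the $C^r$ norm, such that $B_N=B$ outside $U_N$ and
$$
B_N(y)\,u(y)=B(y)\,s(y)\quad\text{as lines, for all } y\in\pi K_N .
$$
\end{lemma}

\begin{proof}
For $y\in\pi K_N$, let $\varphi(y)$ be the small signed angle from the line $u(y)$ to the line $s(y)$. By lemma~\ref{l.directions}, $|\varphi|\le Ce^{-2\gamma t}$ and $\varphi$ has $r'$-H\"older constant at most $C$. Extend $\varphi$ to $X$ with the same two bounds, by McShane's formula and truncation. Put
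$$
\Phi(y)=\varphi(y)\,\max\big(0,\ 1-d(y,\pi K_N)/\delta_N\big).
$$
The $r'$-H\"older constant of $\Phi$ is at most $C+Ce^{-2\gamma t}\delta_N^{-r'}$, which is bounded by \eqref{e.exponents}. Also $\sup|\Phi|\to0$. Since $r<r'$, interpolation gives $\|\Phi\|_r\to0$. Take $B_N(y)=B(y)R_{\Phi(y)}$.
\end{proof}

Next we build a tower over most of $K_N$. Let
$$
q=\Big\lfloor\frac1{16C_0^2\,\nu(Z_N)}\Big\rfloor,
\qquad
Y_N=\big\{\omega\in K_N;\ T^j\pi\omega\notin U_N\text{ for }0<|j|\le2q\big\}.
$$

\begin{lemma}\label{l.returns}
For large $N$ we have $\nu(Y_N)\ge\frac12\nu(Z_N)$.
\end{lemma}

\begin{proof}
The word $\w z_N$ occupies coordinates $j$ with $|j|\le t+C$. For those $j$ and for large $N$, we have $\delta_N\Lip T^j\le\eps_0$. So every sequence in $\pi^{-1}U_N$ shows a neighbor of $\w z_N$ in those coordinates.

Let $n=|\w z_N|$, and let $D_j$ be the set of $\omega\in Z_N$ with $T^j\pi\omega\in U_N$. Take $j>0$ and put $i=\min(j,n)$. A sequence in $D_j$ shows a neighbor of the suffix of length $i$ of $\w z_N$, in prescribed coordinates to the right of those that define $Z_N$. For $j<0$ the same holds with prefixes, on the left. By \eqref{e.indep}, (H3) and (H2),
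$$
\frac{\nu(D_j)}{\nu(Z_N)}\le
\begin{cases}
C_0^3\,\kappa^{|j|}&\text{if }0<|j|<n,\\
C_0^2\,\nu(Z_N)&\text{if }|j|\ge n.
\end{cases}
$$

Fix $j_1$ such that $\sum_{|j|\ge j_1}C_0^3\kappa^{|j|}\le\frac18$. The sets $\pi Z_N$ and $U_N$ shrink to the non-periodic point $x^*$. So for large $N$, the set $D_j$ is empty when $0<|j|<j_1$. Therefore
$$
\sum_{0<|j|\le2q}\frac{\nu(D_j)}{\nu(Z_N)}\le\frac18+4qC_0^2\,\nu(Z_N)\le\frac38 .
$$
Together with \eqref{e.K}, this proves the lemma.
\end{proof}

\subsection{End of the proof}\label{ss.end}

Put $c_0=r\chi/(32C_0^2)$. This positive number does not depend on the cocycle.

\begin{prop}\label{p.drop}
We have $\limsup_{N\to\infty}\LE(B_N)\le\LE(B)-c_0$.
\end{prop}

\begin{proof}
The sets $\sigma^jY_N$, for $-q\le j<q$, are pairwise disjoint. Take $\omega\in Y_N$, and put
$$
M_1=B_N^q(\sigma^{-q}\omega),\qquad M_2=B_N^q(\omega).
$$
Among the $2q$ factors involved, only $B_N(\omega)$ differs from the corresponding value of $B$. By lemmas~\ref{l.directions} and~\ref{l.perturb}, both $\|M_1^{-1}u(\omega)\|$ and $\|M_2u(\omega)\|$ are at most $Ce^{-\gamma q}$. So lemma~\ref{l.cancel} gives
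$$
\log\|M_2M_1\|\le\log\|M_1\|+\log\|M_2\|-2\gamma q+C .
$$

Fix $m\ge1$, and let $g=\frac1m\log\|B_N^m\|$. Applying \eqref{e.blocks} to $M_1$ and to $M_2$, we obtain
$$
\sum_{j=-q}^{q-1}g(\sigma^j\omega)-\log\|M_2M_1\|\ge2\gamma q-Cm .
$$
Now apply proposition~\ref{p.tower} to the tower of height $2q$ over $\sigma^{-q}Y_N$. It yields
$$
\LE(B_N)\le\frac1m\int\log\|B_N^m\|\,d\nu-(2\gamma q-Cm)\,\nu(Y_N).
$$
As $N\to\infty$ we have $\nu(Y_N)\to0$. By lemma~\ref{l.returns}, $\liminf q\,\nu(Y_N)\ge1/(32C_0^2)$. Since $2\gamma>r\chi$, it follows that
$$
\limsup_{N\to\infty}\LE(B_N)\le\frac1m\int\log\|B^m\|\,d\nu-c_0 .
$$
Finally let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t.main}]
Let $\cU$ be any nonempty open subset of $\cE$. We claim that
\begin{equation}\label{e.inf}
\inf_{\cU}\LE\le r\chi/2 .
\end{equation}
Suppose the infimum is $\ell>r\chi/2$. By semicontinuity, the set $\{A\in\cU;\ \LE(A)<\ell+c_0\}$ is open, and it is not empty. By lemma~\ref{l.prepared} it contains a prepared cocycle $B$, and $2\LE(B)\ge2\ell>r\chi$. For large $N$, the cocycle $B_N$ lies in $\cU$, and $\LE(B_N)<\ell$ by proposition~\ref{p.drop}. This contradiction proves \eqref{e.inf}.

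By lemma~\ref{l.elliptic}, the closure $\overline\cE$ is the set of all cocycles in $\cH^r$ that are not uniformly hyperbolic. By \eqref{e.inf}, for each $k\ge1$ the condition $2\LE<r\chi+1/k$ defines an open and dense subset of $\overline\cE$. The theorem follows from Baire's theorem in $\overline\cE$.
\end{proof}

\section{Optimality and the Schr\"odinger case}\label{s.conseq}

\subsection{Proof of proposition~\ref{p.sharp}}

We use the main theorem of \cite{BBB}. It concerns a subshift of finite type with a fully supported ergodic measure that has local product structure, as Gibbs measures do. It states that $\LE$ is continuous, in the $C^r$ topology, on the open set of fiber bunched cocycles.

This applies also to a linear automorphism of $\T^2$. Indeed, in that case the coding map $\pi$ is Lipschitz when $\Omega$ carries the metric with $\vartheta=e^{-\chi}$.

Choose a Lipschitz function $\psi$ that vanishes on a periodic orbit and satisfies $0\le\psi<r\chi/2$ and $\int\psi\,d\mu>\lambda$. The cocycle $A=\diag(e^\psi,e^{-\psi})$ is fiber bunched, and $\LE(A)=\int\psi\,d\mu$. So $\LE>\lambda$ on a neighborhood of $A$. That neighborhood meets the open set $\cE$, because $R_\theta A\in\cE$ for small $\theta\ne0$. \qed

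\subsection{Proof of theorem~\ref{t.schr}}

We first check that section~\ref{s.main} can be carried out among the cocycles of the form $S_W$. Note that
$$
S_{W+\theta}=S_W\,L_\theta,\qquad\text{where }L_\theta=\begin{pmatrix}1&0\\-\theta&1\end{pmatrix}.
$$
In particular the operation \eqref{e.flatten} preserves this class. Rotations were used in three places, and we treat them in turn.

\paragraph{Lemma~\ref{l.elliptic}.}
If $S_{E-V}$ is not uniformly hyperbolic, then \eqref{e.bounded} gives a bounded nonzero solution of $H_x\psi=E\psi$. Truncating it, we get for each $\delta>0$ a finitely supported unit vector $\phi$ with $\|(H_x-E)\phi\|<\delta$.

Take a periodic sequence $\omega'$ such that the potentials of $H_{\pi\omega'}$ and $H_x$ are $\delta$-close on the support of $\phi$. Then the periodic operator $H_{\pi\omega'}$ has spectrum within $2\delta$ of $E$. That spectrum is the closure of the set of energies with elliptic monodromy. So $S_{E+\theta-V}\in\cE$ for some $|\theta|<2\delta$.

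\paragraph{Lemma~\ref{l.prepared}.}
Use the family $S_{W+\theta}$ in place of $R_\theta A$. The trace of the monodromy of $\w e$ is a nonconstant polynomial in $\theta$. So there are arbitrarily small $\theta_-<0<\theta_+$ with $\rho(\theta_-)\ne\rho(\theta_+)$, and the rest of the proof is unchanged.

We may also assume that the vector $v$ in (P2) is not vertical. Indeed $S_W$ sends the vertical line to the horizontal one, so it suffices to move the origin by one step if needed.

\paragraph{Lemma~\ref{l.perturb}.}
The matrix $L_\theta$ subtracts $\theta$ from the slope of a line. Let $\varphi(y)$ be the slope of $u(y)$ minus the slope of $s(y)$. Both lines are close to the non-vertical line $\R v$, so $\varphi$ obeys the same estimates as before. Define $\Phi$ as before, and take $B_N=BL_\Phi$.

\medskip

Thus lemma~\ref{l.elliptic} and inequality \eqref{e.inf} hold within the Schr\"odinger class.

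Let $J$ be an open interval with rational endpoints, and let $k\ge1$. Denote by $\cO_{J,k}$ the set of potentials $V$ for which there is $E\in J$ with
$$
S_{E-V}\in\cE\quad\text{and}\quad 2\LE(S_{E-V})<r\chi+1/k .
$$
This set is open. By what we have just shown, its closure contains every $V$ such that $\Spec(V)$ meets $J$.

The generic $V$ lies on the boundary of none of the sets $\cO_{J,k}$. For such a $V$ and for each $k$, the energies with $2\LE(S_{E-V})<r\chi+1/k$ form an open and dense subset of $\Spec(V)$. The intersection over $k$ is the required residual set. \qed

\section{The quasiperiodic case. Questions}\label{s.qp}

\subsection{Proof of theorem~\ref{t.qp}}

The exponent is continuous at uniformly hyperbolic cocycles. By semicontinuity, it is also continuous where it vanishes. So it is enough to show that if $A\in\cH^r$ is not uniformly hyperbolic, then
\begin{equation}\label{e.seven}
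\liminf_{B\to A}\LE(B)\le\tfrac78\,\LE(A).
\end{equation}
As in \cite{BF}, we use no new matrices. We only change the way in which the orbits sample the values of $A$.

Let $\alpha$ be the rotation number, and let $n$ be a large denominator of its continued fraction. Any $n$ consecutive points of an orbit are at mutual distances greater than $\ell=1/(2n)$. Take $x$ and $v$ as in \eqref{e.bounded}. Put $n_1=\lfloor n/2\rfloor$, and $x_j=x+j\alpha$ for $-n_1\le j<n-n_1$.

Define a continuous map $h\colon\T\to\T$ as follows. It sends the interval $I_j=[x_j-\ell/4,\,x_j+\ell/4]$ to the point $x_j$. It is the identity outside the $\ell/2$-neighborhoods of the points $x_j$, and it is affine on the remaining intervals.

The map $h$ is $2$-Lipschitz, and it tends uniformly to the identity as $n\to\infty$. Hence $B=A\circ h$ tends to $A$ in $\cH^r$. Indeed, at small distances the H\"older quotients of $A$ and of $B$ are both small, uniformly in $n$. At the other distances we use uniform convergence.

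On $Y=I_{-n_1}$, the matrix $B^n$ is constant and equal to $M_2M_1$, where
$$
M_1=A^{n_1}(x_{-n_1}),\qquad M_2=A^{n-n_1}(x).
$$
By \eqref{e.bounded} and lemma~\ref{l.cancel}, we have $\|M_2M_1\|\le\|M_1\|+\|M_2\|$.

Fix $m$, and let $\Lambda_m=\frac1m\int\log\|A^m\|\,d\mu$. By unique ergodicity and \eqref{e.blocks},
$$
\log\|M_2M_1\|\le\tfrac n2\,\Lambda_m+o(n).
$$
The function $g=\frac1m\log\|B^m\|$ converges uniformly to $\frac1m\log\|A^m\|$. So its Birkhoff sums of length $n$ are $n\Lambda_m+o(n)$, uniformly.

The tower of height $n$ over $Y$ has measure $1/4$. Proposition~\ref{p.tower} therefore gives $\LE(B)\le\frac78\Lambda_m+o(1)$. Letting $n\to\infty$ and then $m\to\infty$, we obtain \eqref{e.seven}. \qed

\subsection{Some open questions}

\begin{question}
In the hyperbolic situation, is the strict inequality $2\LE<r\chi$ dense among the cocycles that are not uniformly hyperbolic? The dichotomy would then hold on an open and dense set.
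\end{question}

\begin{question}
For a nonlinear Anosov diffeomorphism, can $\chi$ be replaced by the largest absolute value of the Lyapunov exponents of $(T,\mu)$?
\end{question}

\begin{question}
Consider a generic little H\"older cocycle with values in $\mathit{SL}(k,\R)$, $k\ge3$. Does every gap larger than $r\chi$ in its Lyapunov spectrum come from a dominated splitting? We know of no substitute for lemma~\ref{l.elliptic} in that setting.
\end{question}

\appendix
\section{Appendices}

\subsection{Cancellation in a product of two matrices}

The following inequality expresses Ma\~n\'e's mechanism of sending the expanding direction to the contracting one.

\begin{lemma}\label{l.cancel}
Let $M_1,M_2\in\G$, and let $e$ be a unit vector. Put $a_1=\|M_1^{-1}e\|$ and $a_2=\|M_2e\|$. Then
$$
\|M_2M_1\|\le a_2\|M_1\|+a_1\|M_2\|\le(a_1^2+a_2^2)\,\|M_1\|\,\|M_2\| .
$$
\end{lemma}

\begin{proof}
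Let $f$ be a unit vector orthogonal to $e$. Then
$$
M_2M_1=(M_2e)(M_1^{\top}e)^{\top}+(M_2f)(M_1^{\top}f)^{\top}.
$$
Since $\det M_1=1$, we have $\|M_1^\top f\|=\|M_1^{-1}e\|$. This gives the first inequality. The second follows from $a_i\|M_i\|\ge1$.
\end{proof}

\subsection{Towers}

Let $A$ be a cocycle and let $m\ge1$. Put $g=\frac1m\log\|A^m\|\ge0$ and $b=\log\sup\|A\|$. Denote by $S_ng$ the Birkhoff sums of $g$. Then, for all $n$ and $x$,
\begin{equation}\label{e.blocks}
\log\|A^n(x)\|\le S_ng(x)+2mb .
\end{equation}
To see this, fix $0\le i<m$ and cut the product into blocks of length $m$ that start at the times congruent to $i$ modulo $m$. Fewer than $2m$ factors are left over. Then average over $i$.

\begin{prop}\label{p.tower}
If the measurable sets $Y,TY,\dots,T^{n-1}Y$ are pairwise disjoint, then
$$
\LE(A)\le\int g\,d\mu-\int_Y\big(S_ng-\log\|A^n\|\big)\,d\mu+2mb\,\mu(Y).
$$
\end{prop}

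\begin{proof}
Cut an orbit segment of length $k$ into complete passages through the tower and the gaps between them. Apply \eqref{e.blocks} to each gap. The number of gaps exceeds the number of passages by at most one, so
$$
\log\|A^k(x)\|\le S_kg(x)+2mb-\sum_{\substack{0\le j\le k-n\\ T^jx\in Y}}\big(S_ng-\log\|A^n\|-2mb\big)(T^jx).
$$
Divide by $k$, integrate, and let $k\to\infty$.
\end{proof}

\subsection{Exponentially small perturbations}

We use the following special case of Ruelle's perturbation theorem \cite[theorem 4.1]{R}.

\begin{prop}\label{p.ruelle}
Let $(B_n)_{n\ge0}$ be a bounded sequence in $\G$ such that $\frac1n\log\|B_{n-1}\cdots B_0\|$ converges to $L>0$. Let $0<\gamma<L$, $0<\kappa<1$ and $D>0$. Then there is $C$ with the following property. For every sequence $(B'_n)$ in $\G$ with $\|B'_n-B_n\|\le D\kappa^n$ for all $n$, there is a unit vector $s$ such that
$$
\|B'_{n-1}\cdots B'_0\,s\|\le Ce^{-\gamma n}\quad\text{for all }n\ge0 .
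$$
\end{prop}

Ruelle's statement requires $\sup_n\kappa^{-n/2}\|B'_n-B_n\|$ to be small. To reduce to that case, replace $B'_n$ by $B_n$ for $n<n_1$, where $n_1$ is large and independent of $(B_n')$. Then pull the resulting direction at time $n_1$ back by $B'_{n_1-1}\cdots B'_0$. This changes $C$ by a bounded factor.

\end{document}
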